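# Exact capacities of Ising and trapdoor channels, and a solution of the Q-graph cardinality problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the feedback capacity of the binary Ising channel throughout the open range 1/2 < p < 1. For p ≥ 3/4 it is the free energy of an explicit spin chain with exponentially decaying interactions. For p ≥ 0.85 the same expression is the capacity *without* feedback. Analogous results hold for the trapdoor channel. No finite Q-graph is tight for any of these channels, which answers the cardinality question of Sabag, Huleihel and Permuter in the negative. For every strongly connected unifilar channel, we prove that the Q-graph upper bounds nevertheless converge to the feedback capacity at a polynomial rate. We also prove that this capacity has no finite-letter formula, even for three-state channels.

## 1. Setting and previous results

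Logarithms are natural. A *unifilar channel* has finite alphabets 𝒮, 𝒳, 𝒴, an output law W(y|x,s), and a next state S⁺ = f(S,X,Y). All channels here are *strongly connected*: every state can be reached from every other.

A *policy* chooses X_t as a random function of (S_0, X^{t−1}, Y^{t−1}). Write H_{s,x} for the entropy of W(·|x,s), and put

$$J_n=\sum_{t=1}^n I(X_t,S_{t-1};Y_t\mid Y^{t-1})=H(Y^n)-\sum_{t=1}^n\mathbb E H_{S_{t-1},X_t}.$$

Let V_n(s) be the maximum of J_n when S_0 = s. Policies of the form P(x_t|s_{t−1},y^{t−1}) attain it. By [4, Theorem 3], the feedback capacity is

$$C_{\rm fb}=\lim_n V_n(s)/n\qquad\text{for every }s.$$

We may also use a random S_0, since conditioning on it changes J_n by at most log|𝒮|.

### Q-graphs

A *Q-graph* G is a finite set 𝒬 with an update Q⁺ = g(Q,Y). A law of (S,Q,X) is *stationary* if (S⁺,Q⁺) has the same law as (S,Q). The upper bound of Sabag, Permuter and Pfister [2], in the convex form of [1], is

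$$C_{\rm fb}\le U(G):=\max_{\text{stationary laws}} I(X,S;Y\mid Q).\tag{1}$$

It holds for every G. Indeed, average the laws of (S_{t−1},Q_{t−1},X_t) over t, use H(Y_t|Y^{t−1}) ≤ H(Y_t|Q_{t−1}) and concavity, and pass to a limit.

A *graph-based encoder* is a Q-graph with a stationary law for which S⁺ – Q⁺ – (Q,Y) is a Markov chain. Its *rate* is I(X,S;Y|Q). These encoders give the lower bounds of [1,2].

The original form of (1) assumes that the (S,Q)-graph has a single, aperiodic closed class, and it uses only inputs with a unique stationary law. We want our negative result to cover this form too. Call a nonempty set B ⊂ 𝒮×𝒬 *closed* if it cannot be left under any input. Let U₋(G) be the minimum, over closed B, of the maximum in (1) restricted to laws supported on B. The original bound lies between U₋(G) and U(G): a stationary law on the closed class can be perturbed by mixing it with the stationary law of the uniform input.

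### The two channels

Take 𝒮 = 𝒳 = 𝒴 = {±1}. The output is S with probability p and X with probability 1−p.

- In the **Ising channel**, S⁺ = X.
- In the **trapdoor channel**, S⁺ = SXY, the symbol that was not output.

### Best previous results

- **Cardinality.** The question motivating [1] is whether (1) is always tight for a graph of bounded size. This would give a single-letter capacity formula. As [1] observes, small graphs were tight in every solved case. The 2026 survey [3] still poses the existence of an optimal graph as open.
- **Ising channel.** C_fb is known for p = 1/2 [5] and for p ≤ 1/2 [6]. For p > 1/2, [1] gives numerical bounds about 10⁻³ bits apart.
- **Trapdoor channel.** C_fb is known for p = 1/2 [4], for 0.5 ≤ p ≤ 0.7035 [7], and at one point below 1/2 [1].
- **Without feedback.** To my knowledge, neither capacity was known for any 0 < p < 1. See [6,8] for bounds.
- **Impossibility results.** Probabilistic automata yield uncomputability [12] and exclude certain finite-letter formulas [13] for general finite-state channels without feedback. The preprint [14] states undecidability and finite-letter impossibility results for unifilar feedback capacity, with no connectivity requirement. Its delayed-activation channels have an absorbing state, so they lie outside the Q-graph theory.

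## 2. Results

Let h = −p log p − (1−p) log(1−p), and define θ and a as follows.

| Channel | θ | a |
|---|---|---|
| Ising, 1/2 < p < 1 | (1−p)/p | h/(2p) |
| Trapdoor, 2/3 < p < 1 | (1−p)/(2p−1) | h/2 |

Then 0 < θ < 1. Put b = 1+θ and R = a/(1−θ). All of θ, a, b, R decrease with p. The maps z ↦ ±a − θz send [−R,R] into itself.

For 0 ≤ d ≤ R, let γ(z,y) be the point of [−d,d] nearest to ay − θz, and put

$$\psi(z,y)=byz-a+(|ay-\theta z|-d)_+ .$$

Given y^n, set z_0 = 0 and z_t = γ(z_{t−1},y_t). Define

$$Z_n=\sum_{y^n}\exp\sum_{t=1}^n\psi(z_{t-1},y_t),\qquad \Lambda(d)=\lim_n\frac1n\log Z_n .$$

The limit exists. Since γ contracts by θ and ψ is Lipschitz, changing z_0 changes log Z_n by O(1). Hence log Z_{n+k} = log Z_n + log Z_k + O(1).

For d = R there is no clipping, and Λ(R) equals

$$\boxed{\ \Phi=-a+\lim_n\frac1n\log\sum_{y\in\{\pm1\}^n}\exp\Big(ab\sum_{i<j}(-\theta)^{j-i-1}y_iy_j\Big).\ }$$

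This is the free energy of a Kac–Baker spin chain [18] with alternating couplings. Equivalently, e^{Φ+a} is the spectral radius, on C[−R,R], of the operator

$$F\mapsto e^{bz}F(a-\theta z)+e^{-bz}F(-a-\theta z).$$

**Theorem 1 (feedback capacity).**

(a) For the Ising channel with 1/2 < p < 1, C_fb = min_{0≤d≤R} Λ(d).

(b) For the Ising channel with 3/4 ≤ p < 1, and the trapdoor channel with 0.85 ≤ p < 1, C_fb = Φ.

**Theorem 2 (capacity without feedback).** For the Ising channel with 0.85 ≤ p < 1, and the trapdoor channel with 0.95 ≤ p < 1, the capacity without feedback equals Φ.

**Theorem 3 (no finite graph is tight).** For every channel in Theorem 1, every Q-graph satisfies U₋(G) > C_fb, and every graph-based encoder has rate strictly below C_fb. In the ranges of Theorem 1(b), there are c, c′ > 0, depending on the channel, such that

$$U_-(G)\ge C_{\rm fb}+c\,|\mathcal Q|^{-c'}\qquad\text{for all }G.$$

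**Theorem 4 (the upper bounds converge).** Every strongly connected unifilar channel satisfies

$$C_{\rm fb}=\inf_G\ \max_{\text{stationary laws}}I(X,S;Y\mid Q).$$

For a fixed channel, accuracy ε is attained with O((ε⁻¹ log ε⁻¹)^{|𝒮|−1}) nodes. In contrast, there is a two-state channel with C_fb > 0 on which every graph-based encoder has rate zero.

Fix the alphabets and f. Call a function of W *finite-letter* if it is first-order definable, with real constants, in (ℝ,+,·,<,exp). This includes every nested optimization of information quantities over finitely many random variables whose cardinalities are bounded in terms of the alphabets. Stationarity, Markov-chain and information constraints are all allowed.

**Theorem 5 (no finite-letter formula).** Consider strongly connected, indecomposable unifilar channels with all W(y|x,s) > 0.

(a) For some fixed alphabets and f with |𝒮| = 3, C_fb is not finite-letter.

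(b) For some fixed alphabets and f, it is undecidable, given rational W, whether the one-node Q-graph is tight.

The thresholds 3/4, 0.85 and 0.95 are not optimized. The capacities without feedback at p = 1/2 remain open.

Our converses are duality arguments in the spirit of [8,9]. The idea of reproducing a feedback-optimal output law by inverting the channel comes from work on POST channels [10,11], where the receiver knows the state. The use of probabilistic automata follows [12,13].

## 3. Proof of Theorem 1

### 3.1 An identity and the converse

Given S = s and X = x, both channels satisfy

$$b\,\mathbb EY-\theta\,\mathbb ES^+=s,\qquad a\,(1-\mathbb E[YS^+])=H_{s,x}.\tag{2}$$

To check this, note that 𝔼Y = ps + (1−p)x and H_{s,x} = h(1−sx)/2. For the Ising channel, S⁺ = x. For the trapdoor channel, 𝔼S⁺ = (1−p)s + px and YS⁺ = sx.

Fix any d, any policy and any law of S_0. Put ξ_t = aY_t − θz_{t−1}, and define

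$$\Delta_t=|\xi_t-z_t|-S_t(\xi_t-z_t)\ \ge 0.$$

By (2),

$$-\mathbb EH_{S_{t-1},X_t}=\mathbb E\,[\,bY_tz_{t-1}-a+S_t\xi_t-S_{t-1}z_{t-1}\,].$$

The bracket equals ψ(z_{t−1},Y_t) − Δ_t + S_t z_t − S_{t−1}z_{t−1}. Summing over t gives

$$J_n=H(Y^n)+\mathbb E\sum_{t=1}^n\big(\psi(z_{t-1},Y_t)-\Delta_t\big)+\mathbb E[S_nz_n].\tag{3}$$

By Gibbs' inequality, J_n ≤ log Z_n + R. Therefore

$$C_{\rm fb}\le\Lambda(d)\qquad\text{for every }d\in[0,R].\tag{4}$$

### 3.2 Choosing d

Let 𝒲 be the set of even, convex, 1-Lipschitz functions on [−R,R] that vanish at 0. It is convex, and compact in the uniform norm. For w ∈ 𝒲, define

$$u(z)=\log\sum_{y=\pm1}e^{\,byz-a+w(ay-\theta z)},\qquad \hat u(z)=\min_{|z'|\le R}\{u(z')+|z-z'|\}.$$

Both functions are even and convex. The one-sided derivatives of û are those of u, clipped to [−1,1]. Thus w ↦ û − û(0) is a continuous self-map of 𝒲. By Schauder's theorem there are w ∈ 𝒲 and ρ ∈ ℝ with û = w + ρ.

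This w is continuously differentiable. Let j ≤ 2 be the supremum of the jumps of w′ in (−R,R). Each jump of u′ is θ times a convex combination of two jumps of w′, and clipping cannot enlarge a jump. So j ≤ θj, and j = 0.

Write μ = w′, with one-sided derivatives at ±R. The function μ is continuous, odd and nondecreasing, and |μ| ≤ 1.

From now on, let d be the largest point of [0,R] with u′(d) ≤ 1. Then w + ρ = u on [−d,d]. If d < R, then μ = 1 on [d,R]. Hence, for |z| ≤ d,

$$T_z(y):=e^{\,byz-a+w(ay-\theta z)-u(z)}=e^{\,\psi(z,y)+w(\gamma(z,y))-w(z)-\rho}\tag{5}$$

is a strictly positive probability law on {±1}. Multiplying (5) along a word and summing over words shows that Λ(d) = ρ. Substituting (5) into (3) gives, for every policy,

$$J_n=n\rho-\sum_{t=1}^n\mathbb E\Big[D\big(P_{Y_t|Y^{t-1}}\,\big\|\,T_{z_{t-1}}\big)+\Delta_t\Big]+O(1).\tag{6}$$

The error term has absolute value at most 2R.

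For a given z, abbreviate μ_y = μ(ay−θz) = μ(γ(z,y)). Then μ₊ ≥ μ₋. Differentiating u gives

$$\mu(z)=\sum_yT_z(y)\,(by-\theta\mu_y).\tag{7}$$

The log-odds ℓ(z) = log(T_z(+)/T_z(−)) satisfy

$$\ell(0)=0,\qquad \ell'(z)=2b-\theta(\mu_+-\mu_-)\in[2,2b].\tag{8}$$

### 3.3 The optimal policy

One channel use maps a signed measure on pairs (s,x) linearly to a signed measure π on pairs (y,s⁺). This map is invertible. Direct substitution gives its inverse Γ:

$$\begin{array}{lll}\text{Ising:}&(\Gamma\pi)(s,s)=\pi(s,s)-\theta\pi(-s,s),&(\Gamma\pi)(s,-s)=b\,\pi(s,-s);\\[2pt] \text{trapdoor:}&(\Gamma\pi)(s,s)=\pi(s,s),&(\Gamma\pi)(s,-s)=b\,\pi(s,-s)-\theta\pi(-s,s).\end{array}\tag{9}$$

For |z| ≤ d, put

$$\pi_z(y,s^+)=T_z(y)\,\frac{1+s^+\mu_y}{2},\qquad P_z=\Gamma\pi_z .$$

The signed measure P_z has total mass 1. By (2) and (7), its s-mean is μ(z). Its s-marginal is therefore (1+sμ(z))/2.

Suppose that P_z ≥ 0 for all |z| ≤ d. Take S_0 uniform, and draw X_t from P_{z_{t−1}}(x|S_{t−1}). We claim that 𝔼[S_t|Y^t] = μ(z_t). This holds at t = 0. If it holds at t−1, then given Y^{t−1} the pair (S_{t−1},X_t) has law P_{z_{t−1}}. So (Y_t,S_t) has law π_{z_{t−1}}, which proves the claim at t.

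In particular, all the divergences in (6) vanish. Also Δ_t = 0 almost surely: if ξ_t ≠ z_t, then μ(z_t) = sign ξ_t, so S_t = sign ξ_t. Thus J_n = nρ + O(1). Together with (4), this gives

$$C_{\rm fb}=\rho=\Lambda(d)=\min\Lambda .$$

It remains to prove that P_z ≥ 0 and, for part (b), that d = R.

**Positivity for the Ising channel.** By (9) and symmetry, only P_z(+,+) needs checking.

If T_z(+) ≥ 1/2, then μ₊ ≥ μ₋ gives π_z(+,+) ≥ π_z(−,+). Hence P_z(+,+) ≥ 0.

Suppose instead that T_z(+) < 1/2, so that bT_z(+) ≤ 1. Since z ≥ −R, we have a − θz ≥ −z, and so μ₊ ≥ −μ(z). Therefore

$$P_z(+,-)\le\frac{1-\mu_+}2\le\frac{1+\mu(z)}2=P_z(+,+)+P_z(+,-).$$

Again P_z(+,+) ≥ 0. This proves (a).

**Absence of clipping.** In the ranges of (b), θ ≤ 1/3. Hence θR < a and μ₊ ≥ 0 ≥ μ₋. By (8), m := T_d(+) − T_d(−) is at most tanh(bR). Then (7) gives

$$\mu(d)\le bm+\theta\,\frac{1-m}2\le\frac\theta2+\Big(1+\frac\theta2\Big)\tanh(bR).$$

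- For the Ising channel with p ≥ 3/4, θ ≤ 1/3 and bR < 0.75. So μ(d) < 0.91.
- For the trapdoor channel with p ≥ 0.85, θ ≤ 3/14 and bR < 0.33. So μ(d) < 1/2.

In both cases μ(d) < 1, which forces d = R.

**Positivity for the trapdoor channel.** Now 1−μ₊ and 1+μ₋ lie in [1/2,1], and e^{|ℓ|} ≤ e^{0.66} < 2. Thus π_z(+,−)/π_z(−,+) lies in [1/4,4]. Since θ/b = (1−p)/p < 1/4, (9) gives P_z ≥ 0. This proves (b). ∎

## 4. Proof of Theorem 2

In both channels, S⁺ = X has positive probability from either state, so they are indecomposable. Their capacity without feedback is therefore lim n⁻¹ max I(X^n;Y^n|S_0=s), for either s [15, §§4.6, 5.9]. It is at most C_fb = Φ.

Take d = R, so that Δ_t = 0, and consider the probability law

$$\Pi(y^n,s_n)=\frac1{2Z_n}\exp\sum_{t=1}^n(by_tz_{t-1}-a).$$

Suppose that some law of (S_0,X^n), used without feedback, gives (Y^n,S_n) the law Π. Then (3) gives

$$I(S_0,X^n;Y^n)=J_n\ge\log Z_n-R.$$

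Conditioning on S_0 costs at most log 2, and the theorem follows.

The map from laws of (s_0,x^n) to laws of (y^n,s_n) is a composition of n invertible one-step maps, each acting on two adjacent coordinates. So Π has a unique signed preimage P, of total mass 1. We must show that P ≥ 0.

For a function F on [−R,R]×{±1}, define

$$(\mathcal K_xF)(z,s)=(\Gamma\pi)(s,x),\qquad\text{where }\ \pi(y,s')=e^{byz}F(ay-\theta z,s').$$

Inverting the channel uses from last to first gives

$$P(s_0,x^n)=\frac{e^{-na}}{2Z_n}\,(\mathcal K_{x_1}\cdots\mathcal K_{x_n}1)(0,s_0).\tag{10}$$

Let L = 5 for the Ising channel and L = 2 for the trapdoor channel. In both cases θL ≤ b. Call F *admissible* if it is positive, C¹ in z, and satisfies

$$0\le s\,\partial_z\log F(z,s)\le L.\tag{11}$$

For the trapdoor channel, require also that 1/2 ≤ F(0,+)/F(0,−) ≤ 2.

The constant function 1 is admissible. By (10), it suffices to show that each 𝒦_x preserves admissibility.

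By symmetry under reversing all signs, we check positivity and (11) only at s = +. By (9),

$$(\mathcal K_xF)(z,+)=\alpha\,e^{bz}F(a-\theta z,x)-\beta\,e^{-bz}F(-a-\theta z,+).$$

Here α ∈ {1,b}. Also β = 0, except that β = θ in the two cases (Ising, x = +) and (trapdoor, x = −).

Let r ≥ 0 be the ratio of the second term to the first. If r < 1, the difference is positive, and its logarithmic derivative has the form

$$\frac{(b-\theta u_1)+r\,(b+\theta u_2)}{1-r},\qquad |u_1|,|u_2|\le L.$$

This is nonnegative. It is at most L provided that

$$(b+\theta L)\,\frac{1+r}{1-r}\le L.\tag{12}$$

**Ising channel, p ≥ 0.85.** Here θ ≤ 3/17 and 2bR < 0.711. Since F(·,+) is nondecreasing, r ≤ θe^{2bR} < 0.36. The left side of (12) is at most (35/17)(1.36/0.64) = 4.375 < 5.

**Trapdoor channel, p ≥ 0.95.** Here θ ≤ 1/18, a < 0.1 and R < 0.106. Since −a−θz ≤ 0 ≤ a−θz ≤ R, admissibility gives

$$F(-a-\theta z,+)\le F(0,+)\le2F(0,-)\le2e^{2R}F(a-\theta z,-).$$

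Hence r ≤ 2θe^{2(b+1)R} < 0.2. The left side of (12) is at most (21/18)(1.5) = 1.75 < 2.

For the ratio condition we may take x = − by symmetry. Then

$$\frac{(\mathcal K_-F)(0,+)}{(\mathcal K_-F)(0,-)}=b\,\frac{F(a,-)}{F(-a,-)}-\theta\,\frac{F(-a,+)}{F(-a,-)}\in[\,e^{-4a}-2\theta,\ b\,]\subset[\tfrac12,2].$$

So admissibility is preserved, and P > 0. ∎

## 5. Proof of Theorem 3

We use d and T_z from §3.2. Let τ = min_{z,y} T_z(y) > 0. By (8), the map z ↦ T_z(+) has derivative at least τ.

**Lemma 6.** Every invariant law ν of the Markov chain z ↦ γ(z,Y), Y ∼ T_z, has infinite support.

*Proof.* Let z\* = a/b, the fixed point of z ↦ a − θz. We first show that z\* < d. This is clear if d = R. Otherwise we are in the Ising case, and μ(d) = 1. If d ≤ z\*, then a − θd ≥ d, so μ₊ = 1 at z = d. Then P_d(+,−) = 0, and P_d is concentrated on (+,+). This forces T_d(−) = 0, a contradiction.

For each y, ν dominates τ times its image under γ(·,y). So the support of ν is closed under both maps. The maps are contractions, so the support contains their fixed points ±z\*.

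Since z\* is interior to [−d,d], γ(z,+) = z\* holds only for z = z\*. The orbit of −z\* under γ(·,+) therefore converges to z\* without reaching it. This orbit is an infinite subset of the support. ∎

**Upper bounds.** Fix G and a closed set B, and pick (s,q) ∈ B. Both inputs can produce the output s, and they then lead to different states. Hence B contains {±1}×{q_0}, where q_0 = g(q,s).

Run the optimal policy of §3.3, and run the graph alongside it from q_0. Average the laws of (z_{t−1},S_{t−1},Q_{t−1},X_t,Y_t) over t ≤ n, and take a weak subsequential limit (z,S,Q,X,Y). By continuity of T and γ:

- the law of (S,Q,X) is stationary and supported on B;
- given (z,Q), the output Y has law T_z;
- the law ν of z is invariant;
- C_fb = lim J_n/n = 𝔼H(T_z) − 𝔼H_{S,X}.

By Pinsker's inequality,

$$I(X,S;Y|Q)-C_{\rm fb}=\mathbb E\,D(T_z\|P_{Y|Q})\ge2\,\mathbb E\big(T_z(+)-P_{Y|Q}(+|Q)\big)^2.\tag{13}$$

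The variable P_{Y|Q}(+|Q) takes at most |𝒬| values. By Lemma 6, the law of T_z(+) has infinite support. So (13) is strictly positive, and U₋(G) > C_fb.

In the ranges of Theorem 1(b), d = R and θR < a. Consider the 2^k images of [−R,R] under k-fold compositions of the two maps. Each has ν-mass at least τ^k, and any two are at distance at least 2(a−θR)θ^{k−1}. Their images under z ↦ T_z(+) are thus separated by at least 2c_0θ^k, where c_0 = τ(a−θR)/θ.

Choose k with 2^{k−1} ≤ |𝒬| < 2^k. One of these images is at distance at least c_0θ^k from all the numbers P_{Y|Q}(+|q). Hence (13) is at least 2c_0²(τθ²)^k. This gives the polynomial lower bound.

**Encoders.** Run a graph-based encoder from its stationary law P. By induction, the Markov condition shows that S_t has conditional law P_{S|Q}(·|Q_t) given (Q_0,Y^t). Applying (6) conditionally on Q_0 gives

$$I(X,S;Y|Q)\le C_{\rm fb}-\frac1n\sum_{t=1}^n\mathbb E\,D\big(P_{Y|Q}(\cdot|Q_{t-1})\,\big\|\,T_{z_{t-1}}\big)+O(1/n).$$

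Suppose the rate equals C_fb. Take a weak limit of the time-averaged laws of (z_{t−1},Q_{t−1}). In this limit, P_{Y|Q}(·|Q) = T_z almost surely. The law of z is then invariant for the chain in Lemma 6, yet T_z takes only finitely many values. This contradicts the lemma. ∎

## 6. Proof of Theorem 4

Write C = C_fb and m = |𝒮|.

**Step 1: the differences V_n(s) − nC are bounded.** Conditioning on the state at the boundary between two blocks lowers the output entropy by an amount in [0, log m]. Hence min_s V_n(s) is superadditive, and max_s V_n(s) + log m is subadditive. Fekete's lemma gives

$$\min_sV_n(s)\le nC\le\max_sV_n(s)+\log m.$$

By strong connectivity, deterministic inputs can drive any state s to any state s′ in expected time at most some constant t_0. The arrival time is determined by the outputs. On arrival, run the optimal n-step policy for s′ until time n. Each summand of J_n lies in [0, log|𝒴|], so V_n(s) ≥ V_n(s′) − t_0 log|𝒴|. Therefore

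$$|V_n(s)-nC|\le K_0:=t_0\log|\mathcal Y|+\log m.$$

**Step 2: dual vectors.** For a strictly positive law T on 𝒴^n, let r_n(T,s) be the maximum of D(P_{Y^n}‖T) over deterministic policies started at s.

Every policy is a mixture of deterministic ones, and J_n is the mutual information between the chosen deterministic policy and Y^n. So V_n(s) is the capacity of a finite memoryless channel. By the dual formula for such capacities [15, §4.5], V_n(s) is the minimum of this maximal divergence over all laws T.

Let T_n\* be the average of the m minimizers and the uniform law, and put K = K_0 + log(m+1). Then, for all T and s,

$$r_n(T,s)\ge nC-K,\qquad r_n(T_n^*,s)\le nC+K.\tag{14}$$

Let T_1 be the first marginal of T, and let T^y be the law of the remaining symbols given that the first is y. With r_0 = 0, the chain rule gives

$$r_n(T,s)=\max_x\Big[D(W(\cdot|x,s)\|T_1)+\sum_yW(y|x,s)\,r_{n-1}(T^y,f(s,x,y))\Big].\tag{15}$$

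Fix 0 < ε < 1/2. Call v ∈ ℝ^𝒮 *feasible* if there are 1 ≤ n ≤ ⌈K/ε⌉ and T such that

$$r_n(T,s)\le n(C+\varepsilon)+v(s)\qquad\text{for all }s.$$

Feasible vectors have three properties.

1. By (14), the vector 0 is feasible, and every feasible v has all coordinates at least −2K−1.
2. If v is feasible, so is the coordinatewise minimum of v + 2ε and K + log(1/ε). To see this, replace T by (1−ε)T + εT_n\*.
3. If v is feasible, there are a law T_v on 𝒴 and feasible vectors v_y such that, for all s and x,

$$D(W(\cdot|x,s)\|T_v)+\sum_yW(y|x,s)\,v_y(f(s,x,y))\le v(s)+C+\varepsilon.\tag{16}$$

For property 3, use (15) with v_y = r_{n−1}(T^y,·) − (n−1)(C+ε). When n = 1 this is the feasible vector 0.

**Step 3: the graph.** Consider the feasible vectors in (εℤ)^𝒮 whose coordinates are all at most K + log(1/ε) + ε. By property 1 they form a finite, nonempty set. Let 𝒬 be its set of coordinatewise minimal elements.

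Distinct minimal elements cannot agree in their first m−1 coordinates. Hence |𝒬| = O((ε⁻¹ log ε⁻¹)^{m−1}).

By property 2 and rounding up, for every feasible v there is q ∈ 𝒬 with q ≤ v + 3ε. For q ∈ 𝒬, take the vectors q_y from property 3, and choose g(q,y) ∈ 𝒬 with g(q,y) ≤ q_y + 3ε. Then (16) holds with g(q,y) in place of q_y and 4ε in place of ε.

Average this inequality over any stationary law. The terms 𝔼Q⁺(S⁺) and 𝔼Q(S) cancel, leaving

$$I(X,S;Y|Q)\le\mathbb E\,D(W(\cdot|X,S)\|T_Q)\le C+4\varepsilon.$$

With (1), this proves the formula and the rate. If a connected graph is required, restrict G to one of its closed communicating classes.

**A channel on which all encoders fail.** Take 𝒮 = 𝒳 = {±1}. A fair coin selects either "write" (S⁺ = X) or "hold" (S⁺ = S). The output consists of the coin and a copy of S⁺ flipped with probability 1/4. Independent uniform inputs show that C_fb > 0.

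In a graph-based encoder, the output (hold,+) multiplies the posterior odds of the state by 3. This output can occur arbitrarily many times in a row, and the graph is finite. So the odds at every node of positive probability are 0 or ∞. That is, S is a function of Q.

A "write" output excludes neither value of X, yet S⁺ = X must be determined by Q⁺. So X is also a function of Q, and I(X,S;Y|Q) = 0. ∎

## 7. Proof of Theorem 5

In a unifilar channel the encoder knows the state, so we cannot hide an automaton from it. Instead, we use random audits to force an optimal encoder to simulate one.

Take stochastic matrices A_1,…,A_k on 𝒮, a state o, and a vector η ∈ [−1,1]^𝒮. Let δ_o be the point mass at o. Consider the condition

$$\delta_oA_{j_1}\cdots A_{j_n}\eta\ge0\qquad\text{for all }n\ge0\text{ and all }j_1,\dots,j_n.\tag{17}$$

**The channel.** An input is (c_1,…,c_k,κ,σ) ∈ 𝒮^k×{0,1}×{±1}. In state s, write ω = (s,c_1,…,c_k,κ). Identify the finite set Ω of such tuples with a cyclic group.

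There are three kinds of *modes* e, each with a function φ_e: Ω → [−1/2,1/2].

| Mode e | φ_e(ω) | Next state |
|---|---|---|
| step j, for 1 ≤ j ≤ k | 0 | c_j |
| audit (j,i,l), for 1 ≤ j ≤ k and i,l ∈ 𝒮 | ½·1{s=i}·(1{c_j=l} − A_j(i,l)) | o |
| test | (η(s) − κ)/4 | o |

The channel draws a mode e and an element λ ∈ Ω, independently and uniformly. It outputs (e,λ,ζ), where ζ ∈ {±1} has mean φ_e(ω) if λ = 0, and mean σφ_e(ω+λ) otherwise.

This channel is unifilar and strongly connected, and W > 0. Audits and tests reset the state to o, so it is indecomposable. The entries of W are affine in the A_j and η, with rational coefficients.

As λ varies, ω+λ runs through all of Ω. Hence all rows of W have the same entropy H_0. Consequently C_fb ≤ c\* := log|𝒴| − H_0.

**Lemma 7.** C_fb = c\* if and only if (17) holds.

*Proof.* Assume (17), and start at o. Let β = δ_o A_{j_1}⋯A_{j_n}, where j_1,…,j_n are the steps since the last reset. Given the past and the state s, choose independently

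- c_j ∼ A_j(s,·) for each j,
- κ ∼ Bernoulli(βη), and
- σ uniform.

A step output is independent of the state and input. So, by induction, β is the posterior law of the state. Every φ_e then has conditional mean zero given the past outputs. The outputs are therefore independent and uniform, and J_n = nc\*.

Conversely, assume C_fb = c\*. Let α > 0 be the probability of a reset. Suppose that V_n(o) = nc\* − δ for some n and some δ > 0. Divide time into blocks of length n+1. Each block begins with a visible reset with probability α. Under any policy it thus contributes at most (n+1)c\* − αδ to the total information. This contradicts C_fb = c\*.

So for every n, some policy started at o makes Y^n exactly uniform. Given any output history of length less than n, every φ_e must have conditional mean zero. Let β be the posterior law of the state after that history. The audits give

$$\Pr(S=i,\ c_j=l\mid\text{history})=\beta(i)A_j(i,l).$$

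Hence step j changes β to βA_j. The test gives βη = 𝔼[κ | history] ≥ 0. Every sequence of steps has positive probability, and n is arbitrary, so (17) follows. ∎

**Proof of (a).** Take 𝒮 = {0,1,2}, o = 2 and k = 1, with A(i,·) = Binomial(i,1/2). For t ∈ [0,1], set

$$\eta_t(0)=\frac{t^2}2,\qquad\eta_t(1)=\frac{t^2}2-\frac{3t}4,\qquad\eta_t(2)=\frac{t^2}2-\frac{3t}2+1.$$

Since δ_o A^n = Binomial(2,2^{−n}),

$$\delta_oA^n\eta_t=(2^{-n}-t)(2^{-n}-t/2).$$

Thus (17) holds exactly when the open interval (t/2,t) contains no power of 1/2. The resulting channels W_t depend polynomially on t, and Lemma 7 gives

$$\{t\in[0,1]:C_{\rm fb}(W_t)=c^*(W_t)\}=\{0\}\cup\{2^{-n}:n\ge0\}.$$

The function c\* is finite-letter. If C_fb were also finite-letter, this set would be definable in (ℝ,+,·,<,exp). By Wilkie's theorem [16], every definable subset of ℝ is a finite union of points and intervals. This is a contradiction.

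**Proof of (b).** For some fixed numbers of states and matrices, the following problem is undecidable [17]. The input consists of rational stochastic matrices A_j, a rational initial law π, a set F of states, and a rational threshold χ ∈ [0,1]. The question is whether some word satisfies πA_{j_1}⋯A_{j_n}1_F > χ.

Put η = χ − 1_F. Adjoin a new state o with A_j(o,·) = πA_j and η(o) = πη. Then (17) says exactly that no such word exists. By Lemma 7, it is undecidable whether C_fb = c\*.

For the one-node graph G_1, we have C_fb ≤ U(G_1) ≤ c\*. The equality U(G_1) = c\* says that some stationary law has uniform output. This is a rational linear feasibility problem, so it is decidable. An algorithm deciding whether U(G_1) = C_fb would therefore decide whether C_fb = c\*. ∎
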